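\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Norms of random matrices with independent entries]
{Norms of random matrices with independent entries:\\
the sharp Gaussian constant, and two-sided bounds for all distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric matrix with independent centered Gaussian entries of
arbitrary variances $b_{ij}^2$, and let $M$ be the largest Euclidean norm of its
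rows. Lata\l a, van Handel and Youssef proved that $\E\|X\|\le C\,\E M$. We
obtain the optimal constant: $\E\|X\|\le 2\,\E M+10\max b_{ij}$. Moreover,
$\P(\|X\|\ge 2s)\le C\,\P(M\ge s)$ for every $s$. We also determine $\E\|X\|$ up
to universal constants for independent centered entries with arbitrary
distributions. A special case is the conjecture of Lata\l a and
\'Swi\k{a}tkowski on Rademacher matrices.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a real symmetric $n\times n$ matrix whose entries
$(X_{ij})_{i\le j}$ are independent. For any matrix $A$ we write $\|A\|$ for its
spectral norm, $A_i$ for its $i$th row, and
\[
 M(A)=\max_i\|A_i\|_2\le\|A\| .
\]
The letter $C$ and the symbols $\lesssim$, $\asymp$ refer to universal constants.

\subsection{Gaussian entries}
Let $X_{ij}\sim N(0,b_{ij}^2)$ with $b_{ij}\ge0$, and let $b_*=\max_{ij}b_{ij}$.
Lata\l a conjectured that $\E\|X\|\lesssim\E M(X)$. Van Handel \cite{vH} proved
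this up to a factor $\sqrt{\log\log n}$. Lata\l a, van Handel and Youssef
\cite{LvHY} then proved the conjecture, and its analogue for Schatten norms,
with an unspecified universal constant.

Bounds with the correct leading constant $2$ were known in restricted forms.
\begin{itemize}
\item If the matrix $(b_{ij}^2)$ is positive semidefinite, then
$\E\|X\|\le2\,\E\max_i(\sum_jb_{ij}^2g_j^2)^{1/2}+2b_*$, where the $g_j$ are
independent standard Gaussians \cite[Corollary 4.5]{vH}.
\item Bandeira and van Handel \cite{BvH} proved
$\E\|X\|\le(2+\epsilon)\max_i(\sum_jb_{ij}^2)^{1/2}+C_\epsilon b_*\sqrt{\log n}$;
see \cite{LvHY,BrvH} for refinements. For sparse variance profiles the second
term can be as large as $\E M(X)$, or larger.
\item Comparisons with $2M(X)$ for bounded entries, under a mean-field
assumption on the variances, are given in \cite{BBK}.
\end{itemize}

Our first theorem gives the sharp constant for every variance profile, with no
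dependence on the dimension. It also compares the whole tails of $\|X\|$ and
$2M(X)$. Put $K=13000$, and let $\lambda_k(X)$ be the eigenvalues of $X$.

\begin{thm}\label{thm:A}
Let $X_{ij}\sim N(0,b_{ij}^2)$, and let $s>0$.
\begin{enumerate}
\item[(a)] $\displaystyle \E\,\#\{k:\lambda_k(X)\ge2s\}\le K\sum_i\P(\|X_i\|_2\ge s)$.
\item[(b)] $\P(\|X\|\ge2s)\le(4K+1)\,\P(M(X)\ge s)$, and
\[
 \E M(X)\le\E\|X\|\le2\,\E M(X)+10\,b_* .
\]
\item[(c)] For every integer $p\ge1$, with $\Cat_p=\frac1{p+1}\binom{2p}p$,
\[
 \E\tr X^{2p}\le\Cat_p\sum_i\E\|X_i\|_2^{2p}.
\]
\item[(d)] If $G$ is a rectangular matrix with independent entries
$G_{ij}\sim N(0,b_{ij}^2)$, then
\[
 \E\|G\|\le\E M(G)+\E M(G^{\mathsf T})+10\,b_* .
\]
\end{enumerate}
\end{thm}

The Wigner case $b_{ij}=1$, $n\to\infty$, shows that the factor $2$ in (a) and
(b) is optimal, and that $\Cat_p$ in (c) is optimal for every $p$. Part (d) is
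asymptotically an equality for i.i.d.\ entries and any fixed aspect ratio. We
have not optimized $K$ or $10$, and we do not know whether the term $10b_*$ can
be dropped.

\subsection{Arbitrary entries}
Seginer \cite{Seg} showed that the row and column norms determine the expected
norm of a matrix with i.i.d.\ centered entries, but not that of a weighted
random sign matrix. Another parameter is therefore needed. For $W\subset[n]$,
let $X_W$ be the matrix $X$ with all entries outside $W\times W$ set to zero.
With $\Log k=\max(1,\ln k)$, define
\[
 w_q(X)=\sup_{\|x\|_2,\|y\|_2\le1}\|\langle x,Xy\rangle\|_{L^q},
 \qquad
 \Gamma(X)=\max_{1\le k\le n}\ \min_{|I|\le k}\ w_{\Log k}(X_{I^c}).
\]
We use the same definitions for non-symmetric square matrices.

For $G=(a_{ij}\varepsilon_{ij})$ with independent random signs, Lata\l a and
\'Swi\k{a}tkowski proved
\begin{equation}\label{eq:LS}
 \E\|G\|\gtrsim M(G)+M(G^{\mathsf T})+\Gamma(G)
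\end{equation}
and conjectured the reverse inequality \cite[Theorem 1.1, Conjecture 1.2]{LS}.
(We use the formulation in \cite{Lat}.) Lata\l a \cite{Lat} proved the
conjecture for $a_{ij}\in\{0,1\}$, and up to a factor $\log\log\log n$ in
general. Meller \cite{Mel} treated entries with regularly growing moments, up to
a power of an iterated logarithm. Two-sided bounds without such losses were
also known for Gaussian mixtures; see \cite{LvHY,LS,DW}. Our second theorem has
no dimensional loss and no regularity assumption.

\begin{thm}\label{thm:B}
Let the entries of $X$ be integrable and symmetrically distributed.
\begin{enumerate}
\item[(a)] Let $\widehat X_{ij}=X_{ij}\one\{|X_{ij}|\le2\,\E M(X)\}$. Then
$\Gamma(\widehat X)\le\Gamma(X)$, and
\[
 \E\|X\|\asymp\E M(X)+\Gamma(\widehat X).
\]
\item[(b)] For every $q\ge\max(2,\ln n)$,
\[
 (\E\|X\|^q)^{1/q}\asymp(\E M(X)^q)^{1/q}+w_q(X).
\]
\end{enumerate}
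\end{thm}

Multiplying independent centered entries by independent signs changes $\E\|X\|$
by at most a factor $2$. Also, a rectangular matrix $G$ has the same norm as its
\emph{dilation}
$\left(\begin{smallmatrix}0&G\\G^{\mathsf T}&0\end{smallmatrix}\right)$. So (a)
determines, up to universal constants, the expected norm of every real matrix
with independent centered entries.

\begin{cor}[The Lata\l a--\'Swi\k{a}tkowski conjecture]\label{cor:LS}
For all real $a_{ij}$, the matrix $G=(a_{ij}\varepsilon_{ij})_{i,j\le n}$
satisfies $\E\|G\|\asymp M(G)+M(G^{\mathsf T})+\Gamma(G)$.
\end{cor}

\subsection{Methods and credits}
The proofs of the two theorems are independent of each other.

For Theorem \ref{thm:A}, we dominate Gaussian moments by the moments of an
operator on a tree with \emph{random exponential weights}. The domination
respects the number of visits to each index. This lets us use a different
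Chernoff parameter for each row, which removes the dimension. The use of the
BEST theorem in Gaussian moment enumeration goes back to Lass \cite{Las} and
Bernardi \cite{Ber}. Formulas counting multitype trees, like the one derived
below, are classical; see \cite{BM}. The completion of the square in
\eqref{eq:square} is the easy half of Lehner's formula \cite{Leh}, and the proof
of (c) uses a weighted form of Sidorenko's inequality for trees \cite{Sid}.

For Theorem \ref{thm:B}, we let the matrix act on vector-valued Walsh
polynomials and split this action according to the \emph{set of vertices} that a
monomial uses. A related Fock-space approach to matrix concentration is
developed in \cite{BKNPW}. To pass to a dimension-free bound we adapt the block
decomposition of \cite{LvHY}. For the lower bound we adapt the argument with
disjoint submatrices from \cite{LS}.

\section{The Gaussian case}

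In this section $X_{ij}\sim N(0,b_{ij}^2)$, and we may assume $b_*>0$. Put
\[
 B_{ij}=b_{ij}^2\quad(i\ne j),\qquad B_{ii}=b_{ii}^2/2 .
\]
Let $\xi_1,\dots,\xi_n$ be independent exponential variables of mean one, and
let $\rho_i=\sum_jB_{ij}\xi_j$.

\subsection{Comparison with trees}
A \emph{closed walk} of length $m$ is a sequence $\gamma=(i_0,\dots,i_m)$ in
$[n]$ with $i_m=i_0$. Write $X_\gamma=\prod_{t=1}^mX_{i_{t-1}i_t}$.

A \emph{plane tree} is a finite rooted tree in which the children of each vertex
are ordered. There are $\Cat_p$ plane trees with $p$ edges. A \emph{typed tree}
is a plane tree $T$ with an arbitrary map $\phi:V(T)\to[n]$. Its weight is
\[
 \omega(T,\phi)=\prod_{x\in V(T)}\xi_{\phi(x)}\prod_{xy\in E(T)}B_{\phi(x)\phi(y)}.
\]
Its \emph{contour} is the closed walk of length $2|E(T)|$ obtained by reading the
types along the depth-first tour of $T$. Let $\Omega(\gamma)$ be the total
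weight of the typed trees with contour $\gamma$.

We use two classical results \cite[Section 5.6]{Sta}. Loops and parallel arcs
are allowed, and arcs are distinguishable.

\smallskip\noindent
\emph{BEST theorem.} Suppose each vertex $v$ of a digraph has in-degree and
out-degree $d_v\ge1$. The number of orderings of the arcs into a closed walk
from $r$ is $d_r!\prod_{v\ne r}(d_v-1)!$ times the number of spanning trees
directed towards $r$.

\smallskip\noindent
\emph{Matrix-tree theorem.} If $f$ runs over the parent maps of the trees on
$\{0,\dots,p\}$ rooted at $0$, then
\[
 \sum_f\prod_{k=1}^pc_{kf(k)}
 =\det\Big(\delta_{kl}\sum_{j=0}^pc_{kj}-c_{kl}\Big)_{k,l=1}^p .
\]

\begin{prop}\label{prop:tree}
Let $\mathcal C$ be the set of closed walks with a given length, a given starting
point $r$, and a given number of visits to each index. Then
\[
 \sum_{\gamma\in\mathcal C}\E X_\gamma\le\sum_{\gamma\in\mathcal C}\E\,\Omega(\gamma).
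\]
\end{prop}

\begin{proof}
Assume $\mathcal C\ne\emptyset$. For length zero both sides equal $1$, and for
odd length both vanish. Let the length be $2p\ge2$. Let $d_v$ be the number of
occurrences of $v$ among $i_1,\dots,i_{2p}$, and put
\[
 V=\{v:d_v>0\},\qquad D=d_r!\prod_{v\in V\setminus\{r\}}(d_v-1)! .
\]
Let $\mathcal E$ be the set of sequences $\be=((u_k,v_k))_{k=1}^p$ such that each
$v$ occurs $d_v$ times among $u_1,v_1,\dots,u_p,v_p$. We view $\be$ as a digraph
on $V$ with arcs $u_k\to v_k$, and put $B_\be=\prod_kB_{u_kv_k}$. Let $t(\be)$ be
the number of spanning trees of the underlying undirected multigraph. Let
$a(\be)$ be the number of these whose arcs all point away from $r$. We prove
\begin{equation}\label{eq:middle}
 \sum_{\gamma\in\mathcal C}\E X_\gamma
 \le\frac D{p!}\sum_{\be\in\mathcal E}B_\be\,a(\be)
 =\sum_{\gamma\in\mathcal C}\E\,\Omega(\gamma).
\end{equation}

\emph{The inequality.} Write $(u,v)^+=(u,v)$ and $(u,v)^-=(v,u)$. For all
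indices, including diagonal ones,
\[
 \E X_{ij}X_{kl}=\frac12\sum_{u,v}B_{uv}\sum_{\eta,\eta'\in\{+,-\}}
 \one\{(i,j)=(u,v)^\eta,\ (k,l)=(u,v)^{\eta'}\}.
\]
Each pairing of $2p$ points can be written in $2^pp!$ ways as a sequence of
ordered pairs. Wick's formula therefore gives
\[
 \sum_{\gamma\in\mathcal C}\E X_\gamma=\frac1{4^pp!}\sum_{\be\in\mathcal E}B_\be N(\be).
\]
Here $N(\be)$ counts the following objects. Take two distinguishable copies of
each arc of $\be$. Give each copy a sign, which keeps or reverses its direction
(a loop also has two possible signs). Then order the $2p$ resulting arcs into a
closed walk from $r$.

By the BEST theorem, $N(\be)$ is $D$ times the number of pairs consisting of a
choice of signs for which in- and out-degrees agree, and a spanning tree of the
resulting digraph directed towards $r$. Such a pair is specified by:
\begin{itemize}
\item the underlying spanning tree in $\be$, in $t(\be)$ ways;
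\item the copy used for each tree edge, in $2^{|V|-1}$ ways (the sign of that
copy is then forced);
\item the signs of both copies of each non-tree edge, in $4^{p-|V|+1}$ ways.
\end{itemize}
Indeed, the sign of the unused copy of a tree edge is then determined: the cut
defined by that edge contains no other tree edge, and it must be crossed equally
often in the two directions. Hence $N(\be)\le D\,4^p\,2^{1-|V|}t(\be)$.

Reversing arcs preserves $\mathcal E$, $B_\be$ and $t(\be)$. The average of
$a(\be)$ over all $2^p$ reversals is $2^{1-|V|}t(\be)$. This proves the
inequality in \eqref{eq:middle}.

\emph{The equality.} Take a typed tree with contour in $\mathcal C$. Call its
root $0$ and number the other vertices $1,\dots,p$, in one of $p!$ ways. Let
$v_k$ be the type of $k$, so that $v_0=r$, and let $u_k$ be the type of the
parent of $k$. This defines $\be\in\mathcal E$. Conversely, a numbered typed tree
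with root type $r$ and $\be\in\mathcal E$ has its contour in $\mathcal C$.

Fix $\be\in\mathcal E$, and let $N'(\be)$ be the number of numbered typed trees
that give $\be$. Put
\[
 m_v=\#\{0\le k\le p:v_k=v\},\qquad o_v=\#\{1\le k\le p:u_k=v\},
\]
so that $m_v+o_v=d_v+\one\{v=r\}$. Each of these trees has expected weight
$B_\be\prod_vm_v!$. It remains to show that
\begin{equation}\label{eq:count}
 N'(\be)\prod_{v\in V}m_v!=D\,a(\be).
\end{equation}
If $m_v=0$ for some $v\in V$, both sides vanish. So suppose all $m_v\ge1$.

Let $z_0,\dots,z_p$ be independent exponential variables of mean one, and put
$Z_v=\sum_{l:v_l=v}z_l$. A rooted tree with parent map $f$ has
$\prod_l|f^{-1}(l)|!=\E\prod_kz_{f(k)}$ plane structures. The matrix-tree theorem
with $c_{kl}=z_l\one\{v_l=u_k\}$ gives
\[
 N'(\be)=\E\Big[\prod_vZ_v^{o_v}\,\det(I-PQ)\Big]
 =\E\Big[\prod_vZ_v^{o_v}\,\det(I-QP)\Big],
\]
where $P_{kv}=\one\{u_k=v\}$ and $Q_{vl}=\one\{v_l=v\}z_l/Z_v$ for
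$1\le k,l\le p$ and $v\in V$.

The rows of $QP$ are independent of each other and of $(Z_v)$, because a sum of
i.i.d.\ exponential variables is independent of the normalized summands.
Moreover $\E(QP)_{vu}=n_{uv}/m_v$, where $n_{uv}$ is the number of arcs $u\to v$
in $\be$. By multilinearity of the determinant,
\[
 N'(\be)=\prod_v\frac{(m_v+o_v-1)!}{(m_v-1)!}\cdot
 \frac{\det(m_v\delta_{vu}-n_{uv})_{v,u\in V}}{\prod_vm_v}.
\]
Since $m_v=\sum_un_{uv}+\one\{v=r\}$, the last determinant equals $a(\be)$: apply
the matrix-tree theorem after adding a new root with a single arc to $r$. As
$\prod_v(m_v+o_v-1)!=D$, this proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(c)]
Discard the zero rows and columns, so that all $\rho_i>0$. Fix $\xi$ and a plane
tree $T$ with $p$ edges. The Markov kernel $B_{ij}\xi_j/\rho_i$ has the invariant
measure $\pi_i=\xi_i\rho_i$. Let $\nu$ be the measure on maps $\phi$ obtained by
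giving the root the measure $\pi$ and running this kernel from parents to
children. Every $\phi(x)$ has marginal $\pi$ under $\nu$, and
\[
 \omega(T,\phi)=\nu(\phi)\prod_x\rho_{\phi(x)}^{\deg x-1}.
\]
The exponents are nonnegative and sum to $p-1$. H\"older's inequality gives
\[
 \sum_\phi\omega(T,\phi)\le\sum_i\pi_i\rho_i^{p-1}=\sum_i\xi_i\rho_i^p .
\]
By Proposition \ref{prop:tree}, $\E\tr X^{2p}\le\Cat_p\sum_i\E\xi_i\rho_i^p$.
Finally, $\E\xi_i\rho_i^p\le\E\|X_i\|_2^{2p}$. To see this, expand both sides by
the multinomial theorem, and use $k!\le(2k-1)!!$ for off-diagonal entries and
$2^{-k}(k+1)!\le(2k-1)!!$ for the diagonal entry.
\end{proof}

\subsection{One Chernoff parameter for each row}

\begin{prop}\label{prop:chernoff}
Let $s_1,\dots,s_n\in(0,\lambda)$ satisfy $s_i+s_j\le\lambda$ whenever
$b_{ij}\ne0$. Then
\[
 \E\,\#\{k:\lambda_k(X)\ge\lambda\}
 \le\sum_i\inf_{\alpha>0}\Big(\E e^{\alpha(\|X_i\|_2^2-s_i^2)}\Big)^2 .
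\]
\end{prop}

\begin{proof}
\emph{Step 1: an operator for the tree sums.} Fix $\xi$. Consider the Hilbert
space with orthonormal basis $(\delta_w)$ indexed by the nonempty finite words
over $[n]$. Let $P_i$ be the projection onto the words ending in $i$. We identify
a diagonal matrix $\diag(y_i)$ with $\sum_iy_iP_i$. Define bounded operators
\[
 L\delta_w=\sum_j\sqrt{B_{ij}\xi_j}\,\delta_{wj}\quad(w\text{ ending in }i),
 \qquad S=L+L^*,
\]
and the positive functional
$\tau(A)=\sum_{r\in[n]}\xi_r\langle\delta_r,A\delta_r\rangle$.

For any sequence $\gamma=(i_0,\dots,i_m)$ put
$S_\gamma=P_{i_0}SP_{i_1}\cdots SP_{i_m}$. These operators span a unital
$*$-algebra; let $\mathcal A$ be its norm closure. Each factor $S$ appends or
deletes a letter. The sequences of such moves from a one-letter word back to
itself are exactly the depth-first tours of typed trees. Hence
$\tau(S_\gamma)=\Omega(\gamma)$ if $\gamma$ is closed, and $\tau(S_\gamma)=0$
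otherwise.

Moving the root of a plane tree one step along its tour is a weight-preserving
bijection that shifts the contour cyclically. So $\Omega$ is invariant under
cyclic shifts, that is, $\tau(S_\gamma S_{\gamma'})=\tau(S_{\gamma'}S_\gamma)$.
Thus $\tau$ is a trace on $\mathcal A$. For self-adjoint $A_0\le A_1$ in
$\mathcal A$, it follows that
\begin{equation}\label{eq:mono}
 \tau(e^{A_0})\le\tau(e^{A_1}).
\end{equation}
Indeed, with $A_t=A_0+t(A_1-A_0)$ we have
$\frac d{dt}\tau(e^{A_t})=\tau(e^{A_t/2}(A_1-A_0)e^{A_t/2})\ge0$.

\emph{Step 2: comparison.} Fix $\alpha_i>0$. Let $\theta_i=2\alpha_is_i$ and
$\Theta=\diag(\theta_i)$, and put
\[
 H=\Theta^{1/2}(X-\lambda)\Theta^{1/2},\qquad
 H'=\Theta^{1/2}(S-\lambda)\Theta^{1/2}.
\]
By Sylvester's law of inertia, $\#\{k:\lambda_k(X)\ge\lambda\}$ is the number of
nonnegative eigenvalues of $H$. This is at most $\tr e^H$.

Choose $c$ such that $\Delta_i=c-\lambda\theta_i\ge0$ for all $i$. Expanding the
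powers gives
\[
 \tr(H+c)^N=\sum_\gamma h_N(\gamma)X_\gamma,\qquad
 \tau((H'+c)^N)=\sum_\gamma h_N(\gamma)\Omega(\gamma),
\]
where $\gamma=(i_0,\dots,i_m)$ runs over the closed walks with $m\le N$, and
\[
 h_N(\gamma)=\theta_{i_1}\cdots\theta_{i_m}
 \sum_{k_0+\dots+k_m=N-m}\Delta_{i_0}^{k_0}\cdots\Delta_{i_m}^{k_m}.
\]
This coefficient is nonnegative and is constant on each class $\mathcal C$ of
Proposition \ref{prop:tree}. Hence $\E\tr(H+c)^N\le\E\tau((H'+c)^N)$. Divide by
$N!$ and sum, using dominated convergence on the left and monotone convergence
on the right. We obtain $\E\tr e^H\le\E\tau(e^{H'})$.

\emph{Step 3: completing the square.} Let $y=\diag(\lambda-s_i)$. Then
\begin{equation}\label{eq:square}
 0\le(y^{-1/2}L-y^{1/2})^*(y^{-1/2}L-y^{1/2})=L^*y^{-1}L+y-S .
\end{equation}
By the hypothesis on the $s_i$,
\[
 L^*y^{-1}L=\diag\Big(\sum_j\frac{B_{ij}\xi_j}{\lambda-s_j}\Big)\le\diag(\rho_i/s_i).
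\]
So $S-\lambda\le\diag(\rho_i/s_i-s_i)$, and therefore
$H'\le\diag(2\alpha_i(\rho_i-s_i^2))$. By Step 2 and \eqref{eq:mono},
\[
 \E\,\#\{k:\lambda_k(X)\ge\lambda\}\le\sum_i\E\,\xi_ie^{2\alpha_i(\rho_i-s_i^2)}.
\]
If $2\alpha\max_jb_{ij}^2<1$, then
\[
 \E\,\xi_ie^{2\alpha\rho_i}
 =(1-\alpha b_{ii}^2)^{-2}\prod_{j\ne i}(1-2\alpha b_{ij}^2)^{-1}
 \le\prod_j(1-2\alpha b_{ij}^2)^{-1}
 =\big(\E e^{\alpha\|X_i\|_2^2}\big)^2 .
\]
For other $\alpha$ the last expression is infinite. Now optimize each $\alpha_i$
separately.
\end{proof}

The Chernoff bounds in Proposition \ref{prop:chernoff} are squared. This allows
us to replace them by the actual tail probabilities.

\begin{lem}\label{lem:reverse}
Let $R=\sum_jc_jg_j^2$ be a finite sum, with $c_j\ge0$ and independent standard
Gaussians $g_j$. For every $t>0$,
\[
 \inf_{\alpha>0}\big(\E e^{\alpha(R-t)}\big)^2\le K\,\P(R\ge t).
\]
\end{lem}

\begin{proof}
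We first show that if $Z=\sum_jz_j(g_j^2-1)$ and $2\sum_jz_j^2=1$, then
\begin{equation}\label{eq:anti}
 \E\,e^{-aZ}\one\{Z>0\}\ge\frac1{K(1+a^2/6)}\qquad(a\ge0).
\end{equation}
We have $\E Z=0$, $\E Z^2=1$ and $\E Z^4=3+48\sum_jz_j^4\le15$. By H\"older's
inequality $\E|Z|\ge15^{-1/2}$, so $\E Z_+\ge1/8$.

Let $f(z)=\int_0^{z_+}e^{-ax/2}dx$, so that $f(z)\ge z_+/(1+az_+/2)$. Let
$U=\sum_j2z_j^2g_j^2$, so that $\E U^2\le3$. The function $x^2/(1+ax/2)$ is convex
and increasing on $[0,\infty)$. Jensen's inequality, Gaussian integration by
parts and the Cauchy--Schwarz inequality give, in this order,
\[
 \frac1{64(1+a/16)}\le\E Zf(Z)=\E Uf'(Z)\le\big(3\,\E e^{-aZ}\one\{Z>0\}\big)^{1/2}.
\]
Now \eqref{eq:anti} follows, since $(1+a/16)^2\le(1+6/256)(1+a^2/6)$ and
$3\cdot64^2(1+6/256)\le K$.

The lemma is trivial if $R=0$. If $t\le\E R$, the infimum is at most $1$, and
\eqref{eq:anti} with $a=0$ gives $\P(R\ge t)\ge1/K$.

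If $t>\E R>0$, choose $\alpha\in(0,1/(2\max_jc_j))$ with
$\sum_jc_j/(1-2\alpha c_j)=t$. Put $\psi=\E e^{\alpha(R-t)}$. Under the
probability measure $\psi^{-1}e^{\alpha(R-t)}d\P$, the variable $\alpha(R-t)$ has
the law of
\[
 Y=\sum_jy_j(g_j^2-1),\qquad y_j=\frac{\alpha c_j}{1-2\alpha c_j}.
\]
Thus $1=\psi\,\E e^{-Y}$ and $\P(R\ge t)=\psi\,\E e^{-Y}\one\{Y\ge0\}$, so that
\begin{equation}\label{eq:tilt}
 \P(R\ge t)=\psi^2\cdot\E e^{-Y}\cdot\E e^{-Y}\one\{Y\ge0\}.
\end{equation}
Comparing Taylor coefficients shows that $e^{2y}\ge(1+2y)(1+y^2/3)^2$ for
$y\ge0$. With $a^2=2\sum_jy_j^2$, this gives
\[
 \E e^{-Y}=\prod_je^{y_j}(1+2y_j)^{-1/2}\ge1+a^2/6 .
\]
Insert this bound and \eqref{eq:anti}, for $Z=Y/a$, into \eqref{eq:tilt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(a), (b) and (d)]
Part (a) follows from Proposition \ref{prop:chernoff} with $\lambda=2s$ and
$s_i=s$, together with Lemma \ref{lem:reverse}.

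For (b), put $Q=\sum_i\P(\|X_i\|_2\ge s)$. Applying (a) to $X$ and $-X$ gives
$\P(\|X\|\ge2s)\le\min(1,2KQ)$. Finner's inequality \cite{Fin} states that
$\E\prod_if_i\le\prod_i(\E f_i^2)^{1/2}$ if the $f_i\ge0$ are functions of
independent variables and each variable enters at most two of them. Each
independent entry of $X$ lies in at most two rows, so
\[
 \P(M(X)<s)\le\prod_i\P(\|X_i\|_2<s)^{1/2}\le e^{-Q/2}\le\frac2{2+Q}.
\]
Since $\min(1,2KQ)\le(4K+1)Q/(2+Q)$, the tail bound in (b) follows.

The variable $M(X)$ is a $b_*$-Lipschitz function of the underlying standard
Gaussians, and $4K+1\le e^{11}$. Gaussian concentration therefore gives
\[
 \P\big(\|X\|\ge2\,\E M(X)+2ub_*\big)\le e^{11-u^2/2}\qquad(u\ge0).
\]
As $\int_0^\infty\min(1,e^{11-u^2/2})\,du\le4.7+1/4.7<5$, this proves (b).

For (d), apply Proposition \ref{prop:chernoff} to the dilation of $G$, whose
largest eigenvalue is $\|G\|$. Take $\lambda=s+t$, with $s_i=s$ for the rows of
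$G$ and $s_i=t$ for its columns. Put $Q_1=\sum_i\P(\|G_i\|_2\ge s)$ and
$Q_2=\sum_j\P(\|(G^{\mathsf T})_j\|_2\ge t)$. The rows of $G$ are independent, so
$\P(M(G)\ge s)\ge Q_1/(1+Q_1)$, and likewise for the columns. By Lemma
\ref{lem:reverse},
\begin{align*}
 \P(\|G\|\ge s+t)&\le\min(1,KQ_1)+\min(1,KQ_2)\\
 &\le(K+1)\big[\P(M(G)\ge s)+\P(M(G^{\mathsf T})\ge t)\big].
\end{align*}
For $s=\E M(G)+ub_*$ and $t=\E M(G^{\mathsf T})+ub_*$, this is at most
$e^{11-u^2/2}$. Integrate as before.
\end{proof}

\section{Moment bounds for arbitrary entries}

\subsection{Random signs}
Let $\mathcal T_p$ be the set of plane trees with at most $p$ edges whose
vertices are \emph{distinct} elements of $[n]$. For a symmetric matrix $a$ and a
tree or forest $T$ on a subset of $[n]$, put $a^2(T)=\prod_{uv\in E(T)}a_{uv}^2$.
Summing over the labels from the leaves to the root shows that
\begin{equation}\label{eq:treesum}
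 \sum_{T\in\mathcal T_p}a^2(T)\le n\sum_{j=0}^p\Cat_j\le n4^p
 \qquad\text{if }M(a)\le1 .
\end{equation}
For a symmetric matrix $Y$, let $Y_{[T]}$ be $Y_{V(T)}$ with the entries on the
edges of $T$ set to zero.

\begin{lem}\label{lem:signs}
Let $a$ be a symmetric matrix with zero diagonal and $M(a)\le1$. Let
$Y=(a_{uv}\varepsilon_{uv})$, where $\varepsilon_{uv}=\varepsilon_{vu}$ are
independent random signs. For $q\ge2$ and $p=\lfloor q/2\rfloor+1$,
\[
 \E\|Y\|^q\le C^q\Big(n+\sum_{T\in\mathcal T_p}a^2(T)\,\E\|Y_{[T]}\|^q\Big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: splitting by support.} Let $\mathcal H$ be the space of
$\mathbb R^n$-valued functions of the signs, with
$\|F\|_{\mathcal H}^2=\E\|F\|_2^2$. It has the orthonormal basis
$[v,S]=e_v\prod_{f\in S}\varepsilon_f$, where $v\in[n]$ and $S$ is a set of edges
of the complete graph on $[n]$. We write $F(v,S)$ for the coefficients of $F$.
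Multiplication by $Y$ is the self-adjoint operator
\[
 Y[v,S]=\sum_{u\ne v}a_{uv}\,[u,S\triangle\{uv\}].
\]
The \emph{support} of $[v,S]$ is the set consisting of $v$ and all endpoints of
edges of $S$. Let $Q_W$ be the projection onto the span of the basis vectors with
support $W$.

Consider a move from $[v,S]$, with support $W$, to $[u,S\triangle\{uv\}]$. If
$uv\notin S$, the new support is $W\cup\{u\}$. If $uv\in S$, the move is the
reverse of such a move. So each move adds one vertex to the support, removes
one, or leaves the support unchanged. Accordingly $Y=N+N^*+O$, where
\[
 N[v,S]=\sum_{u\notin W}a_{uv}\,[u,S\cup\{uv\}],\qquad
 O=\sum_WQ_WYQ_W=\sum_WQ_WY_WQ_W .
\]
The key point is that, for $u\notin W$,
\begin{equation}\label{eq:unique}
 [u,S\cup\{uv\}]\quad\text{determines}\quad[v,S],
\end{equation}
because $uv$ is the only edge of $S\cup\{uv\}$ that contains $u$.

To bound $O$, put $\lambda_W=e\,(\E\|Y_W\|^{2p})^{1/2p}$. This is increasing in
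$W$. By hypercontractivity \cite[Theorem 9.21]{OD}, a polynomial $f$ of degree at
most $d$ in the signs satisfies $\|f\|_{L^r}\le(r-1)^{d/2}\|f\|_{L^2}$ for
$r\ge2$. By Minkowski's inequality the same holds for $\mathbb R^n$-valued
polynomials. For $r=2p/(p-1)$ and $d=p-1$, the factor $(r-1)^{d/2}$ is at most
$e$. H\"older's inequality now gives
\begin{equation}\label{eq:hyper}
 \|Y_WF\|_{\mathcal H}\le\lambda_W\|F\|_{\mathcal H}\qquad\text{if }\deg F\le p-1 .
\end{equation}

\emph{Step 2: weighted norms.} For nonempty $W\subset[n]$, define $\Psi_0(W)=1$
and
\[
 \Psi_{k+1}(W)=(1+\lambda_W^2)\Psi_k(W)+\max_{v\in W}\sum_{u\in[n]}a_{uv}^2\Psi_k(W\cup\{u\}).
\]
By induction, each $\Psi_k$ is increasing in $W$. Put
$\|F\|_{(k)}^2=\sum_W\Psi_k(W)\|Q_WF\|_{\mathcal H}^2$. In the next display, $W$
is the support of $[v,S]$. By \eqref{eq:unique}, the Cauchy--Schwarz inequality
and the monotonicity of $\Psi_k$,
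\begin{align*}
 \|NF\|_{(k)}^2&=\sum_{v,S}F(v,S)^2\sum_{u\notin W}a_{uv}^2\Psi_k(W\cup\{u\}),\\
 \|N^*F\|_{(k)}^2&\le\sum_{v,S}\Psi_k(W)\sum_{u\notin W}F(u,S\cup\{uv\})^2\le\|F\|_{(k)}^2 .
\end{align*}
Suppose $\deg F\le p-1$. Since $Q_W$ does not raise the degree, \eqref{eq:hyper}
gives
\[
 \|OF\|_{(k)}^2\le\sum_W\lambda_W^2\Psi_k(W)\|Q_WF\|_{\mathcal H}^2 .
\]
Together, these bounds give $\|YF\|_{(k)}^2\le3\|F\|_{(k+1)}^2$. Apply this to
$F=Y^{p-1}e_v,\dots,Ye_v,e_v$ in turn. We obtain
\begin{equation}\label{eq:trace}
 \E\tr Y^{2p}=\sum_v\|Y^pe_v\|_{(0)}^2\le3^p\sum_v\Psi_p(\{v\}).
\end{equation}

\emph{Step 3: solving the recursion.} Let $\mathcal F_k(W)$ be the set of forests
with at most $k$ edges that consist of vertex-disjoint plane trees on subsets of
$[n]$, one rooted at each element of $W$. We claim that
\begin{equation}\label{eq:forest}
 \Psi_k(W)\le2^k\Sigma_k(W),\qquad
 \Sigma_k(W):=\sum_{T\in\mathcal F_k(W)}a^2(T)\,(2+\lambda_{V(T)}^2)^k .
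\end{equation}
This is clear for $k=0$. For the induction step, let $v$ attain the maximum in
the definition of $\Psi_{k+1}(W)$. Since $\sum_{u\in W}a_{uv}^2\le1$,
\[
 2^{-k}\Psi_{k+1}(W)\le(2+\lambda_W^2)\Sigma_k(W)+\sum_{u\notin W}a_{uv}^2\Sigma_k(W\cup\{u\}).
\]
The first term is at most $\Sigma_{k+1}(W)$, because $\lambda_W\le\lambda_{V(T)}$.
For the second term, take $u\notin W$ and $T\in\mathcal F_k(W\cup\{u\})$, and
attach $u$ to $v$ as its first child. This maps the pairs $(u,T)$ injectively
into $\mathcal F_{k+1}(W)$. It preserves the vertex set and multiplies $a^2(T)$ by
$a_{uv}^2$. So the second term is also at most $\Sigma_{k+1}(W)$, and
\eqref{eq:forest} follows.

\emph{Step 4: conclusion.} By \eqref{eq:trace} and \eqref{eq:forest},
\[
 \E\tr Y^{2p}\le C^p\sum_{T\in\mathcal T_p}a^2(T)\big(1+\E\|Y_{V(T)}\|^{2p}\big).
\]
Write $Y_{V(T)}-Y_{[T]}=A+A^{\mathsf T}$, where $A$ contains the entries in the
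positions (parent, child). The rows of $A$ have disjoint supports and norm at
most $1$, so $\|Y_{V(T)}\|\le2+\|Y_{[T]}\|$.

The Hilbert--Schmidt bound gives $\|Y_{[T]}\|^2\le p+1$. Since $q<2p\le q+2$, we
have $\|Y_{[T]}\|^{2p}\le(p+1)\|Y_{[T]}\|^q$ and $\|Y\|^q\le1+\tr Y^{2p}$. The
lemma now follows from \eqref{eq:treesum}.
\end{proof}

\subsection{Symmetric distributions}
From now on, the entries of $X$ are symmetrically distributed. Suppose $X'$ is
obtained by setting $X_{ij}$ and $X_{ji}$ to zero whenever $|X_{ij}|$ lies in a
prescribed set, which may depend on $\{i,j\}$. Then $2X'-X$ has the same law as
$X$. Hence
\begin{equation}\label{eq:contr}
 \E\Phi(X')\le\E\Phi(X)\qquad\text{for every convex }\Phi\ge0 .
\end{equation}
In particular, truncating or deleting entries does not increase $w_q$, and
$\Gamma(\widehat X)\le\Gamma(X)$.

\begin{prop}\label{prop:moment}
Let $\sigma>0$ satisfy $\E\|X_i\|_2^2\le\sigma^2$ for all $i$, and write
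$M=M(X)$. For $q\ge2$ and $\mu\in(0,\infty]$,
\[
 \E\|X\|^q\one\{M\le\mu\}\le C^qn\,\big(\E M^q\one\{M\le\mu\}+\sigma^q+w_q(X)^q\big).
\]
\end{prop}

\begin{proof}
The diagonal of $X$ has norm at most $M$, so it suffices to treat the
off-diagonal part $X'$. Condition on the absolute values of the entries, and
write $\E_\varepsilon$ for the expectation over their signs. Apply Lemma
\ref{lem:signs} to $X'/R$, where $R=\max(M,\sigma)$. Since $R\ge\sigma$, we get
\[
 \E_\varepsilon\|X'\|^q\le C^q\Big(nR^q+\sum_{T\in\mathcal T_p}
 \prod_{uv\in E(T)}\frac{X_{uv}^2}{\sigma^2}\ \E_\varepsilon\|X'_{[T]}\|^q\Big).
\]
Multiply by $\one\{M\le\mu\}$, drop this indicator in the sum over $T$, and take
expectations. The matrix $X'_{[T]}$ is independent of the entries on the edges of
$T$. By \eqref{eq:treesum} with $a_{uv}^2=\E X_{uv}^2/\sigma^2$, the expectation
of the sum is at most $n4^p\max_T\E\|X'_{[T]}\|^q$.

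The unit sphere of $\mathbb R^{V(T)}$ has a $\frac14$-net $\mathcal N$ with at
most $9^{p+1}$ points, and
$\|X'_{[T]}\|\le2\max_{x,y\in\mathcal N}|\langle x,X'_{[T]}y\rangle|$. By
\eqref{eq:contr},
\[
 \E\|X'_{[T]}\|^q\le2^q\,81^{p+1}w_q(X)^q .
\]
As $p\le q$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
The lower bound is trivial. For the upper bound we may assume
$0<\E M(X)^q<\infty$. Apply Proposition \ref{prop:moment} with $\mu=\infty$ and
$\sigma=(\E M(X)^q)^{1/q}$, and use $n^{1/q}\le e$.
\end{proof}

\section{The dimension-free bound for arbitrary entries}

We need a standard consequence of the Hoffmann-J\o rgensen inequality.

\begin{lem}\label{lem:HJ}
Let $S$ be a finite sum of independent, symmetrically distributed vectors in a
finite-dimensional normed space, each of norm at most $\kappa$. If
$\P(\|S\|>t)\le\frac14e^{-\beta}$ for some $t,\beta>0$, then
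\[
 (\E\|S\|^q)^{1/q}\le(t+\kappa)(1+2q/\beta)\qquad(q\ge1).
\]
\end{lem}

\begin{proof}
By \cite[Proposition 6.7]{LT}, $\P(\|S\|>2u+\kappa)\le4\P(\|S\|>u)^2$ for all
$u>0$. Iterating gives $4\P(\|S\|>2^j(t+\kappa)-\kappa)\le e^{-2^j\beta}$ for all
integers $j\ge0$. Hence $\P(\|S\|>u(t+\kappa))\le e^{-u\beta/2}$ for $u\ge1$. So
$\|S\|/(t+\kappa)$ is stochastically dominated by $1+2\xi/\beta$, where $\xi$ is
exponential of mean one. Finally, $\|\xi\|_{L^q}\le q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
Put $m=\E M(X)$, which we may assume is positive. Write $Z=\widehat X$,
$\Gamma=\Gamma(Z)$ and $\sigma=8m$.

\smallskip
\emph{Step 1: truncation.} We claim that
\begin{equation}\label{eq:trunc}
 \E\|X-Z\|\le2m,\qquad\max_i\E\|Z_i\|_2^2\le\sigma^2 .
\end{equation}
By Markov's inequality, with probability at least $\frac12$ no entry exceeds $2m$
in absolute value. For $i\le j$, consider the event that $X_{ij}$ is the only
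entry on or above the diagonal that does. These events are disjoint, so by
independence
\[
 m\ge\E\max_{i\le j}|X_{ij}|
 \ge\frac12\sum_{i\le j}\E|X_{ij}|\one\{|X_{ij}|>2m\}\ge\frac12\E\|X-Z\| .
\]
Next, $R=\|Z_i\|_2^2$ satisfies $\operatorname{Var}R\le4m^2\E R$. If
$\E R>64m^2$, Chebyshev's inequality gives $\P(R\le\E R/4)\le1/9$. Then
$m\ge\E\sqrt R\ge\frac89\cdot4m$, a contradiction. This proves \eqref{eq:trunc}.

\smallskip
\emph{Step 2: layers.} For the upper bound it remains to show that
$\E\|Z\|\lesssim m+\Gamma$. Let $N_0=8$ and $N_{k+1}=N_k^5$. Choose sets $I_k$
with $|I_k|\le N_k$ and $w_{\ln N_k}(Z_{I_k^c})\le\Gamma$, taking $I_k=[n]$ if
$N_k\ge n$. Define $V_0=\emptyset$ and
\[
 V_{k+1}=V_k\cup I_k\cup\{j:\E Z_{ij}^2>\sigma^2N_k^{-3}\text{ for some }i\in V_k\}.
\]
By induction $|V_k|\le N_k$, since $2N_k+N_k^4\le N_{k+1}$. The layers
$U_k=V_k\setminus V_{k-1}$, $k\ge1$, partition $[n]$. Write
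\[
 Z=Z'+F+F^{\mathsf T}.
\]
Here $Z'$ contains the entries in $U_k\times U_l$ with $|k-l|\le1$, and $F$
contains those with $l\ge k+2$.

\smallskip
\emph{Step 3: distant layers.} The entries of $F$ are independent and centered,
and $\E F_{ij}^2\le\sigma^2N_k^{-3}$ for $i\in U_k$. Let $A$ be the off-diagonal
part of $FF^{\mathsf T}$. Then
\[
 \E\|A\|_{\mathrm{HS}}^2=\sum_{i\ne i'}\sum_j\E F_{ij}^2\,\E F_{i'j}^2
 \le2\sum_{k\ge1}|U_k||V_k|\,\sigma^4N_k^{-3}\le\sigma^4 .
\]
Since $\|F\|^2\le M(Z)^2+\|A\|_{\mathrm{HS}}$, we get $\E\|F\|\le m+\sigma$.

\smallskip
\emph{Step 4: adjacent layers.} Let $J_k=U_k\cup U_{k+1}$. Then
\[
 Z'=\sum_{k\text{ odd}}Z_{J_k}+\sum_{k\text{ even}}Z_{J_k}-\sum_{k\ge2}Z_{U_k}.
\]
Each of the three sums is block diagonal, so $\|Z'\|\le3\max_{k\ge1}\|Z_{J_k}\|$.
The event $\mathcal G=\{M(Z)\le100m\}$ has probability at least $0.99$. On this
event, $\|Z_{J_1}\|\le100m\sqrt{N_2}$.

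For $k\ge2$ put $q=\ln N_{k-2}\ge2$. The set $J_k$ is disjoint from $I_{k-2}$, so
$w_q(Z_{J_k})\le\Gamma$. Also $|J_k|\le N_{k+1}=e^{125q}$. Proposition
\ref{prop:moment}, applied to the $J_k\times J_k$ submatrix, gives
\[
 \E\|Z_{J_k}\|^q\one_{\mathcal G}\le\big(C(m+\Gamma)\big)^q .
\]
By Markov's inequality,
$\P(\mathcal G,\ \|Z_{J_k}\|>e^2C(m+\Gamma))\le N_{k-2}^{-2}$. These
probabilities sum to at most $1/32$. Hence $\P(\|Z'\|>C'(m+\Gamma))\le1/8$ for a
universal constant $C'$.

Lemma \ref{lem:HJ} with $q=1$, $\beta=\ln2$ and $\kappa=2m$ now gives
$\E\|Z'\|\lesssim m+\Gamma$. This completes the upper bound.

\smallskip
\emph{Step 5: the lower bound.} Put $\Lambda=\E\|X\|$. Then $m\le\Lambda$, and
$\E\|Z\|\le\Lambda$ by \eqref{eq:contr}. For each $k$ we must find a set $I$ with
$|I|\le k$ and $w_{\Log k}(Z_{I^c})\lesssim\Lambda$. Note that for $x,y$ in the
unit ball, $\langle x,Zy\rangle$ is a sum of independent symmetric terms bounded
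by $2m$.

Let $h=\lfloor\sqrt k\rfloor$. Fix a universal $k_0\ge3$ such that
$9/h\le\frac14k^{-1/4}$ whenever $k\ge k_0$. If $k<k_0$, take $I=\emptyset$ and
apply Lemma \ref{lem:HJ}, using $\P(|\langle x,Zy\rangle|>8\Lambda)\le1/8$.

Now let $k\ge k_0$. Call $W\subset[n]$ \emph{bad} if $|W|\le h$ and
$\P(\|Z_W\|>2\Lambda)>1/h$. There cannot be $h$ disjoint bad sets. Otherwise,
independence of the corresponding submatrices would give
\[
 \P(\|Z\|>2\Lambda)\ge1-(1-1/h)^h>\tfrac12,
\]
contradicting Markov's inequality. Let $I$ be the union of a maximal family of
disjoint bad sets. Then $|I|\le h^2\le k$, and no subset of $I^c$ is bad.

Let $x,y$ lie in the unit ball and be supported on $I^c$. The set
$W=\{i:x_i^2+y_i^2>2/h\}$ has at most $h$ elements and is not bad. By
\eqref{eq:trunc},
\[
 \E\langle x,(Z-Z_W)y\rangle^2
 \le2\sum_{(i,j)\notin W\times W}x_i^2y_j^2\,\E Z_{ij}^2\le8\sigma^2/h .
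\]
Therefore
\[
 \P\big(|\langle x,Zy\rangle|>2\Lambda+\sigma\big)\le\frac1h+\frac8h\le\frac14k^{-1/4}.
\]
Lemma \ref{lem:HJ} with $q=\ln k$ and $\beta=q/4$ gives
$w_{\Log k}(Z_{I^c})\le9(2\Lambda+\sigma+2m)\lesssim\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LS}]
The lower bound is \eqref{eq:LS}. For the upper bound, let $X$ be the dilation of
$G$. Then $M(X)=\max(M(G),M(G^{\mathsf T}))$ is deterministic, so $\widehat X=X$.
By Theorem \ref{thm:B}(a), it suffices to show that
$\Gamma(X)\lesssim M(X)+\Gamma(G)$.

The term $k=1$ in $\Gamma(X)$ is at most $w_2(X)\le2M(X)$. For $2\le k\le2n$, put
$k'=\lfloor k/2\rfloor$. Choose $I\subset[n]$ with $|I|\le k'$ and
$w_{\Log k'}(G_{I^c})\le\Gamma(G)$. Let $J=I\cup(n+I)$, so that $|J|\le k$. Then
\[
 w_{\Log k}(X_{J^c})\le2\,w_{\Log k}(G_{I^c})\lesssim w_{\Log k'}(G_{I^c})\le\Gamma(G).
\]
Here we used $\Log k\le3\Log k'$ and the standard consequence
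$\|S\|_{L^{3q}}\lesssim\|S\|_{L^q}$, $q\ge1$, of hypercontractivity for linear
combinations $S$ of independent signs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKNPW} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and
R. Wang, \emph{Matrix concentration and equivalent operators on Fock spaces},
arXiv:2610.01982.

\bibitem{BvH} A. S. Bandeira and R. van Handel, \emph{Sharp nonasymptotic bounds
on the norm of random matrices with independent entries}, Ann. Probab. 44 (2016).

\bibitem{BBK} F. Benaych-Georges, C. Bordenave and A. Knowles, \emph{Spectral
radii of sparse random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56
(2020).

\bibitem{Ber} O. Bernardi, \emph{An analogue of the Harer--Zagier formula for
unicellular maps on general surfaces}, Adv. in Appl. Math. 48 (2012).

\bibitem{BM} O. Bernardi and A. H. Morales, \emph{Counting trees using
symmetries}, J. Combin. Theory Ser. A 123 (2014).

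\bibitem{BrvH} T. Brailovskaya and R. van Handel, \emph{Extremal random matrices
with independent entries and matrix superconcentration inequalities},
arXiv:2401.06284.

\bibitem{DW} G. Dai and K. Wang, \emph{Sharp injective norm bounds for
inhomogeneous Gaussian tensors and sparse extensions}, arXiv:2611.02813.

\bibitem{Fin} H. Finner, \emph{A generalization of H\"older's inequality and some
probability inequalities}, Ann. Probab. 20 (1992).

\bibitem{Las} B. Lass, \emph{D\'emonstration combinatoire de la formule de
Harer--Zagier}, C. R. Acad. Sci. Paris S\'er. I Math. 333 (2001).

\bibitem{Lat} R. Lata\l a, \emph{On the spectral norm of Rademacher matrices},
arXiv:2405.13656.

\bibitem{LS} R. Lata\l a and W. \'Swi\k{a}tkowski, \emph{Norms of randomized
circulant matrices}, Electron. J. Probab. 27 (2022); arXiv:2106.03139.

\bibitem{LvHY} R. Lata\l a, R. van Handel and P. Youssef, \emph{The
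dimension-free structure of nonhomogeneous random matrices}, Invent. Math. 214
(2018).

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces},
Springer, 1991.

\bibitem{Leh} F. Lehner, \emph{Computing norms of free operators with matrix
coefficients}, Amer. J. Math. 121 (1999).

\bibitem{Mel} R. Meller, \emph{Spectral norm of matrices with independent entries
up to polyloglog}, arXiv:2512.23673.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge
University Press, 2014.

\bibitem{Seg} Y. Seginer, \emph{The expected norm of random matrices}, Combin.
Probab. Comput. 9 (2000).

\bibitem{Sid} A. Sidorenko, \emph{A partially ordered set of functionals
corresponding to graphs}, Discrete Math. 131 (1994).

\bibitem{Sta} R. P. Stanley, \emph{Enumerative Combinatorics}, vol. 2, Cambridge
University Press, 1999.

\bibitem{vH} R. van Handel, \emph{On the spectral norm of Gaussian random
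matrices}, Trans. Amer. Math. Soc. 369 (2017), 8161--8178.

\end{thebibliography}

\end{document}
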